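\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathbb E}
\newcommand{\pP}{\psi_{\rm P}}
\newcommand{\fP}{\varphi_{\rm P}}
\newcommand{\eP}{e_{\rm P}}
\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\boldsymbol\pi}
\newcommand{\ts}{\mathsf t}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Optical absorption and Jahn--Teller dynamics\\ of a strongly coupled polaron}
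\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optical absorption spectrum of the Fr\"ohlich polaron in $\R^3$, without cutoffs, as the coupling constant $\alpha$ tends to infinity. It converges to the absorption spectrum of the electron in the frozen Pekar potential. Each line has width of order $\alpha^{-1}$, and its shape is the spectral density of an explicit Gaussian random matrix. We then follow the polaron after the absorption. The electron now occupies a threefold degenerate level, so there is no spectral gap. We prove that up to times of order $\alpha^2$ the system follows a \emph{random} solution of the adiabatic Landau--Pekar equations. This solution breaks rotation symmetry, and the law of its axis is determined by the quantum fluctuations of the initial field.\\
\textbf{Keywords:} polaron dynamics, optical conductivity, Franck--Condon principle, Landau--Pekar equations, conical intersection.\\
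\textbf{Mathematics Subject Classification:} 35Q40, 81Q20, 81V70.
\end{abstract}

\section{Introduction}

An electron in a polar crystal polarizes the lattice and, at large coupling $\alpha$, is bound in the resulting potential well. The theory of this state by Landau and Pekar \cite{LaPe,Pe} predicts a binding energy, an effective mass and an optical absorption band. The first two have been derived from the Fr\"ohlich Hamiltonian \cite{DV,LT,BS1,BS2,Br}. We know of no theorem on the third, although absorption is a principal way of observing polarons. It is a question about the real-time evolution deep inside the continuous spectrum.

The evolution at strong coupling is well understood if the electron starts in the ground state of its well. Leopold, Mitrouskas, Rademacher, Schlein and Seiringer \cite{LMRSS} showed that the Landau--Pekar equations then describe the reduced densities up to times of order $\alpha^2$, the time scale of the phonons. Quantum fluctuations of the field matter only for the finer approximation in norm. Their proof rests on the spectral gap of the electron Hamiltonian. A polaron that has absorbed a photon is not covered, because the first excited level of the well is threefold degenerate.

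This paper treats both the absorption and the evolution that follows it. In both problems the fluctuations act at leading order. They determine the shape of the absorption lines. They also split the degenerate level by a small random amount, and the dynamics amplifies this splitting to a distortion of order one along a random axis.

\subsection{Model and results}

The Hilbert space is $\mathcal H=L^2(\R^3)\otimes\F$, with $\F$ the bosonic Fock space over $L^2(\R^3)$. We use the strong coupling units of \cite{LMRSS}. Thus $a(f)$ is $\alpha^{-1}$ times the usual annihilation operator, $[a(f),a^*(g)]=\alpha^{-2}\la f,g\ra$, and $\N=\int dy\,a_y^*a_y$ is $\alpha^{-2}$ times the number of phonons. The Fr\"ohlich Hamiltonian is
\begin{equation}
H=-\Delta+\N+\phi(G_x),\qquad \phi(f)=a(f)+a^*(f),\qquad G_x(y)=\sqrt{2/\pi}\,|x-y|^{-2}.
\end{equation}
The Fourier transform of $G_x$ is $|k|^{-1}e^{-ik\cdot x}$. The Weyl operator $W(\varphi)=e^{\alpha^2(a^*(\varphi)-a(\varphi))}$ shifts $a$ by $\varphi$. We set
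\[
V_\varphi(x)=2\Re\la G_x,\varphi\ra,\qquad h_\varphi=-\Delta+V_\varphi,\qquad \sigma[\rho]=\int dx\,\rho(x)G_x,\qquad \sigma_\psi=\sigma[|\psi|^2].
\]
The Pekar functional $\mathcal G(\psi,\varphi)=\la\psi,h_\varphi\psi\ra+\|\varphi\|_2^2$, with $\|\psi\|_2=1$, has minimum $\eP$. Up to translations and a phase it has a unique minimizer $(\pP,\fP)$, which is radial, with $\pP>0$ and $\fP=-\sigma_{\pP}$ \cite{Li}.

The operator $h=h_{\fP}$ has infinitely many negative eigenvalues $e_0<e_1<\dots$. For an eigenvalue $e$ we write $P_e$ for the eigenprojection and $R_e$ for the reduced resolvent, with the abbreviations $P_n=P_{e_n}$ and $R_n=R_{e_n}$. The ground state is $\pP$. The level $e_1$ is spanned by three orthonormal functions $\psi_i(x)=x_i\varrho(|x|)$ with $\varrho>0$ (see Section~\ref{s:pekar}). The Hessian of the Pekar energy in the real part of the field is $1-K$, where
\[
\la f,Kf\ra=\la\pP,V_fR_0V_f\pP\ra\quad\text{for real }f .
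\]
Its kernel is spanned by the three functions $\partial_j\fP$.

At total momentum zero, $H$ acts on $\F$ as $H_0=p^2+\N+\phi(G_0)$, where the electron momentum $p$ equals minus the momentum of the phonons. This operator has a unique ground state $\Psi_\alpha$, with energy $E_\alpha=\inf\operatorname{spec}H$ \cite{Mi,LMM}. The \emph{absorption measure} is
\begin{equation}
\mu_\alpha(B)=\la p_3\Psi_\alpha,\one_B(H_0-E_\alpha)\,p_3\Psi_\alpha\ra,\qquad B\subset\R .
\end{equation}
By Kubo's formula, the real part of the zero-temperature optical conductivity at frequencies $\omega>0$ is proportional to $\omega^{-1}\mu_\alpha(d\omega)$. Its counterpart for a frozen field is the Franck--Condon measure
\[
\mu_{\rm FC}(B)=\la p_3\pP,\one_B(h-e_0)\,p_3\pP\ra,\qquad\text{where here }p=-i\nabla .
\]

\begin{definition}\label{d:M}
Let $e>e_0$ be a negative eigenvalue of $h$, let $(\psi_i)$ be a real orthonormal basis of $\Ran P_e$, and let $g_{ij}=\sigma[\psi_i\psi_j-\delta_{ij}\pP^2]$. We denote by $M_e$ the centered Gaussian symmetric matrix on $\Ran P_e$ with covariance
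\[
\E\,(M_e)_{ij}(M_e)_{kl}=\la g_{ij},(1-K)^{-1/2}g_{kl}\ra .
\]
\end{definition}

The $g_{ij}$ are orthogonal to the kernel of $1-K$, so the covariance is finite.

\begin{theorem}\label{t:abs}
The following hold as $\alpha\to\infty$.
\begin{enumerate}
\item[(a)] $\mu_\alpha$ converges weakly to $\mu_{\rm FC}$.
\item[(b)] Let $e>e_0$ be a negative eigenvalue of $h$ and $u_e=P_ep_3\pP$. For every $F\in C_c(\R)$,
\begin{equation}\label{e:line}
\int F\big(\alpha(\omega-e+e_0)\big)\,\mu_\alpha(d\omega)\longrightarrow\E\,\la u_e,F(M_e)u_e\ra .
\end{equation}
\item[(c)] For $e=e_1$ we have $u_e\ne0$, and the limit equals $\|u_e\|_2^2\,\E F(w_0X_0+w_2X_2)$. Here $w_0,w_2>0$ are given in \eqref{e:w}, $X_0$ is a standard normal variable, and $X_2$ is independent of $X_0$ with density
\begin{equation}\label{e:dens}
(3\pi)^{-1/2}\Big[\big(\tfrac94\lambda^2-1\big)e^{-3\lambda^2/4}+2e^{-3\lambda^2}\Big].
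\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
In units of the phonon energy, the first line lies at $(e_1-e_0)\alpha^2$ and has width of order $\alpha$. It is not Gaussian: its fourth cumulant is $-\frac52w_2^4$.

The conductivity $\omega^{-1}\mu_\alpha$ also converges weakly. Indeed, second order perturbation theory in the total momentum gives $\int\omega^{-1}d\mu_\alpha\le\frac14$, while $\int\omega^{-1}d\mu_{\rm FC}=\frac14$ because $p_3\pP=\frac i2(h-e_0)x_3\pP$. Hence the frequencies in $(0,e_1-e_0-\delta)$ carry a vanishing fraction of the absorption, for every $\delta>0$. They include the transition to the relaxed excited state, in which the field has adjusted to the excited electron.
\end{remark}

We turn to the evolution after absorption in the first line. From now on $\psi_i$ and $g_{ij}$ refer to $e_1$, unless stated otherwise, and $\psi_u=\sum_iu_i\psi_i$ for $u\in\mathbb C^3$.

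\begin{definition}\label{d:axial}
Let $v\in\R^3$ be a unit vector. The \emph{axial solution} $(\psi^v_\tau,\varphi^v_\tau)$ solves the adiabatic Landau--Pekar equation
\begin{equation}\label{e:LP}
i\partial_\tau\varphi^v_\tau=\varphi^v_\tau+\sigma_{\psi^v_\tau},\qquad\varphi^v_0=\fP .
\end{equation}
Here $\varphi^v_\tau$ is invariant under all orthogonal maps that send $v$ to $\pm v$, and $\psi^v_\tau$ is the ground state of $h_{\varphi^v_\tau}$ among the functions that are odd under reflection in the plane $v^\perp$.
\end{definition}

By Lemma~\ref{l:axial} this solution exists for small $\tau$, and $\psi^v_0=\psi_v$. Up to the sign of $\psi^v_\tau$ it depends only on the axis $\pm v$.

The entries of the matrix $(\alpha\phi(g_{ij}))$ are commuting self-adjoint operators that do not depend on $\alpha$. In a state $\Upsilon\in\F$ they form a random symmetric matrix, which almost surely has simple spectrum. Let $v_1,v_2,v_3$ be its eigenvectors. For a unit vector $u\in\mathbb C^3$ we define a probability measure $\nu$ on the set of axes by
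\begin{equation}\label{e:nu}
\int b\,d\nu=\E_\Upsilon\sum_{j=1}^3|v_j\cdot u|^2\,b(v_j).
\end{equation}

\begin{theorem}\label{t:dyn}
There is $T>0$ with the following property. Let $u\in\mathbb C^3$ and $\Upsilon\in\F$ be unit vectors independent of $\alpha$, and let $\Psi_t=e^{-iHt}\,\psi_u\otimes W(\fP)\Upsilon$. Then for every $f\in L^2(\R^3)$, with $\tau=t/\alpha^2$,
\begin{equation}\label{e:dyn}
\big\la\Psi_t,O\otimes e^{i\phi(f)}\Psi_t\big\ra-\int\nu(dv)\,\la\psi^v_\tau,O\psi^v_\tau\ra\,e^{2i\Re\la f,\varphi^v_\tau\ra}\longrightarrow0
\end{equation}
as $\alpha\to\infty$. The convergence is uniform in $\alpha^{3/2}(\log\alpha)^4\le t\le T\alpha^2$ and in the operators $O$ on $L^2(\R^3)$ with $\|O\|\le1$. In particular, for these times,
\[
\Big\|\operatorname{Tr}_\F|\Psi_t\ra\la\Psi_t|-\int\nu(dv)\,|\psi^v_\tau\ra\la\psi^v_\tau|\Big\|_{\rm tr}\longrightarrow0 .
\]
\end{theorem}

\begin{remark}
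If $\Upsilon$ is rotation invariant, for instance the vacuum, then the frame $(v_j)$ is uniformly distributed and
\[
\nu(dv)=3|v\cdot u|^2\,dv ,
\]
with $dv$ the normalized surface measure. The limiting state of the electron is then mixed. So no single solution of the Landau--Pekar equations describes the reduced densities, in contrast to \cite{LMRSS}, even though the initial state is a Pekar product with the electron in an eigenstate.
\end{remark}

\begin{remark}
The theorems come without rates. Theorem~\ref{t:abs} does not resolve frequencies on the scale $\alpha^{-2}$ of a single phonon. As in \cite{LMRSS}, the constant $T$ is small and independent of $\alpha$.
\end{remark}

Three time scales enter the proofs. For $t\sim\alpha$ the field is frozen and the electron sees a static random matrix. This gives Theorem~\ref{t:abs}, once the fluctuations in the true ground state are identified. For $t\sim\alpha^{3/2}$ five field modes start to move, and components that begin on the upper levels of the random matrix run into level crossings. We show that they pass through without turning their axis. For $\alpha^{3/2}\ll t\le T\alpha^2$ the gap is of order $\tau^2$, and we control the fluctuations by a Lyapunov function adapted to this singular scaling.

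Section~\ref{s:prel} collects the tools, including the analysis of the five-mode model. Theorems~\ref{t:abs} and~\ref{t:dyn} are proved in Sections~\ref{s:abs} and~\ref{s:dyn}.

\paragraph{Comparison with the literature.}
The Landau--Pekar equations were derived for increasing ranges of time in \cite{FS,FG,Gr,LRSS}. The scale $\alpha^2$ was reached in \cite{M,LMRSS}, and \cite{FRS} proved that the gap persists near the minimizer. All results at that scale concern the nondegenerate ground state of the electron. The fluctuation frame, and the elimination of the electron by its reduced resolvent, are taken from these works.

The Bogoliubov correction to $E_\alpha$ was established in \cite{FSe} for a confined polaron and in \cite{BS1,MMS} on $\R^3$. Eigenfunctions of the confined model were expanded in \cite{BM}. We need the law of the field in the translation invariant ground state, and obtain it by a separate argument. It uses the localization method of \cite{LT} and the classical idea of a collective coordinate \cite{Gro}. The ground state was studied at leading order in \cite{LS}, where the sum rule above is used to show that the effective mass diverges.

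In physics, the picture of absorption in a frozen fluctuating field goes back to Pekar \cite{Pe} and Lax \cite{Lax}. Other approximations predicted a dominant peak at the relaxed excited state \cite{KED,DDG}. Monte Carlo data \cite{MNP} and the analyses in \cite{DCM,KD} support the Franck--Condon picture at large $\alpha$. Jahn--Teller line shapes for impurity models were computed in \cite{TI,OB}, and the profile \eqref{e:dens} is known from that literature. What is new in Theorem~\ref{t:abs} is the derivation from $H$.

Propagation through level crossings has been studied in finite dimensions, for trajectories that arrive with nonzero velocity \cite{Ha,FKG}. Here the state starts at rest on a triple crossing, and there are infinitely many degrees of freedom.

\section{Preliminaries}\label{s:prel}

\subsection{Notation}

Constants $C,c>0$ do not depend on $\alpha$ or on time. We write
\[
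\|\Phi\|_{\pm1}=\|(1-\Delta)^{\pm1/2}\Phi\|,\qquad \N_+=\N+3\alpha^{-2},
\]
and $\la X\ra$ for the expectation in the state under discussion. For real $f$ let $a(f)=q(f)+i\pi(f)$ with self-adjoint $q(f),\pi(f)$. Then $\phi(f)=2q(f)$, and for normalized $f$,
\[
[q(f),\pi(f)]=\tfrac i{2}\alpha^{-2},\qquad a^*(f)a(f)=q(f)^2+\pi(f)^2-\tfrac12\alpha^{-2}.
\]
We often use the Schr\"odinger representation of $\F$. In it $q$ is a white noise of variance $(2\alpha)^{-2}$, $a=(2\alpha^2)^{-1}\nabla_q$, and $\N$ is the Ornstein--Uhlenbeck operator.

Let $\mathbb S$ be the space of real symmetric traceless $3\times3$ matrices, with scalar product $\tr AB$ and orthonormal basis $\ts_1,\dots,\ts_5$. For a unit vector $v$ put $n_v=vv^T-\frac13$. Then $|n_v|^2=\frac23$ and $\sum_a\ts_a^2=\frac53$.

\subsection{Properties of the Pekar minimizer}\label{s:pekar}

Denote the translates of the minimizer by $\psi_y,\varphi_y$. By \cite[Lemmas 2.6 and 2.7 and their proofs]{FRS}, which rely on \cite{Le},
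\begin{equation}\label{e:coerc}
\mathcal G(\psi,\varphi)-\eP\ge c\inf_{y,\vartheta}\big(\|\psi-e^{i\vartheta}\psi_y\|_{H^1}^2+\|\varphi-\varphi_y\|_2^2\big).
\end{equation}
In particular $1-K\ge c$ on the orthogonal complement of the $\partial_j\fP$. The operator $K\ge0$ is trace class \cite[Section 2.4]{LMRSS}. The function $\fP$ lies in every $H^k$, and eigenfunctions of $h$ with negative eigenvalue decay exponentially. Since $V_{\partial_j\fP}=[\partial_j,h]$, we have $P_eV_{\partial_j\fP}P_e=0$ for every $e$. This is the orthogonality stated after Definition~\ref{d:M}.

The potential $V_{\fP}=-4\pi^2\pP^2*|x|^{-1}$ has an attractive Coulomb tail and a strictly positive Laplacian. For radial potentials with positive Laplacian, the second level with angular momentum $0$ lies strictly above the first level with angular momentum $1$ \cite{BGM}. Hence $\Ran P_1$ is exactly the lowest triplet with angular momentum $1$.

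Decomposing into angular momenta $0$ and $2$, we can write
\begin{equation}\label{e:g}
g_{ij}=\delta_{ij}\,g_0+\beta\sum_a(\ts_a)_{ij}f_a ,
\end{equation}
with $g_0$ radial and $f_1,\dots,f_5$ real and orthonormal. The map $\sigma$ is injective and $\psi_i(0)=0\ne\pP(0)$, so $\beta>0$ and $g_0\neq0$. We put $\bq=\sum_aq(f_a)\ts_a$ and $\bp=\sum_a\pi(f_a)\ts_a$. The widths in Theorem~\ref{t:abs} are
\begin{equation}\label{e:w}
w_0^2=\la g_0,(1-K)^{-1/2}g_0\ra,\qquad w_2^2=\beta^2\la f_1,(1-K)^{-1/2}f_1\ra .
\end{equation}

\begin{lemma}\label{l:axial}
For small $T$, the axial solution exists, is unique and is smooth on $[0,T]$. With $g_v=\sum_{ij}v_iv_jg_{ij}$,
\begin{equation}\label{e:exp}
\varphi^v_\tau=\fP+(e^{-i\tau}-1)g_v+O(\tau^3),\qquad
\sum_a\la f_a,\Re\varphi^v_\tau\ra\,\ts_a=-\tfrac12\beta\tau^2(1+O(\tau^2))\,n_v .
\end{equation}
The spectrum of $h_\tau=h_{\varphi^v_\tau}$ near $e_1$ consists of a simple eigenvalue $e_\tau$, with eigenfunction $\psi^v_\tau$, and a double eigenvalue $e_\tau+\gamma_\tau$, where
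\[
\gamma_\tau=\beta^2\tau^2(1+O(\tau^2)).
\]
The eigenfunctions can be chosen real and within $O(\tau^2)$ in $H^1$ of $\psi_v$ and of $\psi_w$, $w\perp v$, respectively.
\end{lemma}

\begin{proof}
On odd functions, $e_1$ is the simple and isolated ground state energy of $h$. So the right side of \eqref{e:LP} is smooth on symmetric fields near $\fP$, and the equation is locally well posed. By uniqueness $\varphi^v_{-\tau}=\overline{\varphi^v_\tau}$. Hence $h_\tau$ is even in $\tau$ and $\sigma_{\psi^v_\tau}=g_v-\fP+O(\tau^2)$. Together with axial symmetry this gives \eqref{e:exp}.

Up to a multiple of the identity, the matrix of $h_\tau-h$ on $\Ran P_1$ is $-\tau^2\beta^2n_v+O(\tau^4)$. Perturbation theory in each symmetry class gives the remaining claims. The two upper eigenvalues coincide by axial symmetry.
\end{proof}

\subsection{Bounds on creation and annihilation operators}

\begin{lemma}\label{l:LY}
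Split $G_x=G_x^<+G_x^>$ at $|k|=\Lambda\ge1$. Then $\|G_x^<\|_2\le C\Lambda^{1/2}$ and
\begin{align}
|\la\Phi,a(G^>_x)\Phi'\ra|&\le C\Lambda^{-1/2}\big(\|\Phi\|_1\|\N_+^{1/2}\Phi'\|+\|\N_+^{1/2}\Phi\|\,\|\Phi'\|_1\big),\label{e:LY}\\
\|a(G_x)\Phi\|_{-1}+\|a^*(G_x)\Phi\|_{-1}&\le C\|\N_+^{1/2}\Phi\|_1 .\label{e:LY2}
\end{align}
If $G_x$ is projected onto a fixed subspace of modes, \eqref{e:LY2} holds with the number operator of these modes. Moreover, $H+C$ is comparable to $1-\Delta+\N$, uniformly in $\alpha\ge1$.
\end{lemma}

\begin{proof}
This is the commutator method of \cite{LY}. One writes $G_x^>$ as the divergence in $x$ of a vector of $L^2$-norm $C\Lambda^{-1/2}$ and integrates by parts.
\end{proof}

With the abbreviation $\phi=\phi(G_x-\sigma_{\pP})$ we have
\begin{equation}\label{e:frame}
\widetilde H:=W(\fP)^*HW(\fP)=\eP+h-e_0+\N+\phi .
\end{equation}
Let $\mathcal M_e=P_e\phi P_e$. Suppose that $\Xi_t\in\Ran P_e\otimes\F$ solves $i\partial_t\Xi_t=(\N+\mathcal M_e-D)\Xi_t$, where $D$ acts on $\F$. A direct computation gives
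\begin{equation}\label{e:res}
(h-e+\N+\phi-i\partial_t)(1-R_e\phi)\Xi_t=\big(D-\phi R_e\phi-R_e[\N,\phi]+R_e\phi(\mathcal M_e-D)\big)\Xi_t .
\end{equation}
Here $R_e$ is bounded from $H^{-1}$ to $H^1$.

We use the following form of Duhamel's formula. Let $\Psi_t$ be an exact solution and let $\Psi'_t$ solve the same equation up to a residual $\rho_t$. If both are bounded in $\|\cdot\|_1$, then
\begin{equation}\label{e:duh}
\tfrac d{dt}\|\Psi_t-\Psi_t'\|^2\le2|\la\Psi_t-\Psi'_t,\rho_t\ra|\le C\|\rho_t\|_{-1}.
\end{equation}
For exact solutions, the required bound follows from energy conservation and Lemma~\ref{l:LY}.

\subsection{Bogoliubov Hamiltonian}

Let $\mathcal A=\la\pP,\phi R_0\phi\pP\ra=\la q,Kq\ra$, so that $0\le\mathcal A\le C\N_+$. In an eigenbasis of $K$, the operator $\N-\mathcal A$ is a sum of harmonic oscillators and of three free particles. The latter are the zero modes, whose coordinates we call $q_0\in\R^3$. Hence
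\[
\N-\mathcal A=E_{\rm B}+\mathbb B,\qquad E_{\rm B}=\tfrac1{2\alpha^2}\operatorname{Tr}\big(\sqrt{1-K}-1\big),\qquad\inf\operatorname{spec}\mathbb B=0 .
\]
The oscillators have a joint ground state $\Upsilon_{\rm B}$, which is independent of $\alpha$. In this state the variables $\alpha\phi(f)$, for real $f\perp\partial_j\fP$, are jointly Gaussian with covariance $(1-K)^{-1/2}$. Since $1-K\ge c$ on these modes,
\begin{equation}\label{e:bog}
\mathbb B\ge c\alpha^{-2}\big(1-|\Upsilon_{\rm B}\ra\la\Upsilon_{\rm B}|\big),\qquad\N_+\le C\big(\mathbb B+|q_0|^2+\alpha^{-2}\big).
\end{equation}
If $\Upsilon$ is a fixed unit vector with finitely many phonons, the expectation of $\widetilde H-\eP$ in $(1-R_0\phi)\pP\otimes\Upsilon$ is $\la\Upsilon,(\N-\mathcal A)\Upsilon\ra+O(\alpha^{-3})$. This gives the known bound
\begin{equation}\label{e:upper}
E_\alpha\le\eP+E_{\rm B}+o(\alpha^{-2}).
\end{equation}

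\subsection{Jahn--Teller dynamics}

Let $\mathcal K$ be an auxiliary Hilbert space and $0<\hbar\le1$. On $L^2(\mathbb S;\mathbb C^3\otimes\mathcal K)$ let $Q_a$ be the coordinates and $Y_a=-i\hbar\partial_a$. The matrices $\mathbf Q=\sum Q_a\ts_a$ and $\mathbf Y=\sum Y_a\ts_a$ act on $\mathbb C^3$. We study
\begin{equation}\label{e:JT}
i\hbar\,\partial_s\Xi_s=\big(\tfrac12|Y|^2+\mathbf Q\big)\Xi_s .
\end{equation}
Rotations are generated by the conserved operators $\J(A)=A-[A,Q]\cdot\nabla$, with $A$ antisymmetric. We call $\Xi_0$ \emph{regular} if it is smooth, has compact support in the set of matrices with simple spectrum, and has bounded total angular momentum. Regular vectors are dense.

Let $\lambda_j(Q),v_j(Q)$ be the eigenvalues and eigenvectors of $Q$, and define $\nu$ by
\[
\int b\,d\nu=\sum_j\int dQ\,b(v_j)\,|v_j\cdot\Xi_0(Q)|^2 .
\]
Our main tool is the operator $\mathcal D_s=|Y|^2+2s\mathbf Y+\frac23s^2$. Consider a fixed $Y\in\mathbb S$, with lowest eigenvalue $y_{\min}$ and corresponding eigenvector $v=v(Y)$. Then
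\begin{equation}\label{e:D}
\mathcal D_s=|Y+sn_v|^2+2s(\mathbf Y-y_{\min})\ge c\big(|Y+sn_v|^2+s^2(1-vv^T)\big),
\end{equation}
because $y_{\min}$ has distance at least $s/2$ from the other eigenvalues if $|Y+sn_v|\le s/4$. Thus $\la\mathcal D_s\ra$ is small exactly when the electron is in a state $v$ and the field has been accelerated uniformly in the direction $-n_v$.

\begin{lemma}\label{l:JT}
Let $\Xi_0$ be regular and normalized, and let $S\ge1$. With constants depending on $\Xi_0$,
\begin{equation}\label{e:mom}
\|Q^mY^n\Xi_s\|\le C_{m,n}S^{2|m|+|n|}\qquad\text{for }0\le s\le S .
\end{equation}
In the state $\Xi_S$, for every $b\in C^1_b(\mathbb S)$,
\begin{gather}
\la\mathcal D_S\ra\le CS^C\hbar^{1/8},\qquad\la|Q-\tfrac S2Y|^2\ra\le CS^2+CS^C\hbar^{1/16},\label{e:JT1}\\
\Big|\la b(Y/S)\ra-\int b(-n_v)\,\nu(dv)\Big|\le C_bS^C\hbar^{1/16}+o(1),\label{e:JT2}
\end{gather}
where $o(1)$ refers to $\hbar\to0$ and does not depend on $S$.
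\end{lemma}

\begin{proof}
Give $Q$ degree two and $Y$ degree one. The Heisenberg derivative of a monomial is a sum of monomials of lower degree with bounded coefficients. So \eqref{e:mom} follows by induction. Put $D(s)=\la\Xi_s,\mathcal D_s\Xi_s\ra$.

\emph{Step 1: short times.} We have $\nabla\lambda_j=n_{v_j}$. Therefore $\Theta_j=-s\lambda_j-s^3/9$ solves $\partial_s\Theta_j+\frac12|\nabla\Theta_j|^2+\lambda_j=0$. Its characteristics $Q\mapsto Q-\frac{s^2}2n_{v_j}$ preserve $v_j$. There is $s_0\in(0,1]$, depending on $\Xi_0$, such that those starting in the support of $\Xi_0$ meet no crossing for $s\le s_0$.

Transport $v_jv_j^T\Xi_0$ along them as a half-density, and call the result $A_j$. Then $\sum_je^{i\Theta_j/\hbar}A_j$ solves \eqref{e:JT} up to $O(\hbar^2)$, so it equals $\Xi_s$ up to $O(\hbar)$. On its $j$-th term, $Y$ acts as $-sn_{v_j}+O(\hbar)$. Consequently
\begin{equation}\label{e:s0}
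D(s_0)\le C\hbar,\qquad\la\Xi_{s_0},b(Y/s_0)\Xi_{s_0}\ra=\int b(-n_v)\,\nu(dv)+o(1).
\end{equation}

\emph{Step 2: the derivative of $D$.} Let $L_1,L_2,L_3$ be the standard basis of antisymmetric matrices, so that $\tr L_kL_l=-2\delta_{kl}$ and $\sum L_k^2=-2$. Put $\J_k=\J(L_k)$. The antisymmetric matrix $\Gamma=\frac i\hbar\sum_{ab}[\ts_a,\ts_b]Q_aY_b$ satisfies $\tr L_k\Gamma=L_k-\J_k$, where the trace is taken over the matrix indices only. Hence
\[
\tfrac i\hbar[\mathbf Q,\mathbf Y]=\Gamma-\tfrac53=-\tfrac23+\tfrac12\sum_kL_k\J_k .
\]
Since also $\frac i\hbar[\mathbf Q,|Y|^2]=-2\mathbf Y$, we obtain
\begin{equation}\label{e:dD}
\dot D=s\sum_k\la L_k\J_k\ra .
\end{equation}

Let $\eta=\hbar^{1/4}$. Let $\vartheta$ be smooth, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. With $\operatorname{ad}_Q=[Q,\cdot\,]$ acting on matrices,
\[
L_k=\vartheta(\operatorname{ad}_Q/\eta)L_k+[Q,X_k],\qquad X_k=\frac{1-\vartheta(\operatorname{ad}_Q/\eta)}{\operatorname{ad}_Q}L_k,\qquad|\nabla^mX_k|\le C_m\eta^{-1-m}.
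\]
The operators $\J_k$ are conserved, so by \eqref{e:mom},
\[
\la[Q,X_k]\J_k\ra=-i\hbar\tfrac d{ds}\la X_k\J_k\ra+O(\hbar\eta^{-3}S).
\]
After integration by parts, these terms contribute $O(\hbar\eta^{-3}S^3)$ to the time integral of \eqref{e:dD}.

Let $N(Q)$ project onto those $v_i$ for which $|\lambda_i-\lambda_j|\le\eta$ for some $j\ne i$. Because $v_i^TL_kv_i=0$, the matrix $\vartheta(\operatorname{ad}_Q/\eta)L_k$ is unchanged if multiplied by $N$ from both sides. Moreover $N$ commutes with rotations, and $\Xi_s$ has bounded angular momentum. Thus
\begin{equation}\label{e:Dint}
D(s)\le C\hbar\eta^{-3}S^3+C\int_{s_0}^sds'\,s'\|N\Xi_{s'}\|^2 .
\end{equation}

\emph{Step 3: a Morawetz estimate.} At a point $Q$ define
\[
y^i=v_i\cdot\Xi_s(Q),\qquad y^i_{kl}=\sum_a(v_k^T\ts_av_l)\;v_i\cdot(Y_a\Xi_s)(Q).
\]
Note that $\sum_ky^i_{kk}=0$. Let $m(s)^2$ be the integral over $Q$ of
\[
\sum_i\ \sum_{k\ne l,\ |\lambda_k-\lambda_l|\le\eta}\big(|y^i_{kk}-y^i_{ll}|^2+|y^i_{kl}|^2\big).
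\]
The function $\Phi_+=\eta\log\tr e^{Q/\eta}$ is convex, and $|\nabla^m\Phi_+|\le C_m\eta^{1-m}$ for $m\ge1$. With $\omega_k=e^{\lambda_k/\eta}/\tr e^{Q/\eta}$, its Hessian in the eigenbasis of $Q$ is the form
\[
z\mapsto\eta^{-1}\sum_{k<l}\omega_k\omega_l|z_{kk}-z_{ll}|^2+\sum_{k\ne l}\frac{\omega_k-\omega_l}{\lambda_k-\lambda_l}|z_{kl}|^2 .
\]
Any pair of eigenvalues contains the largest or the smallest one. Hence $\Phi(Q)=\Phi_+(Q)+\Phi_+(-Q)$ satisfies $\la Y\cdot\Phi''Y\ra\ge c\eta^{-1}m(s)^2$. Now
\[
\tfrac d{ds}\Re\la\nabla\Phi\cdot Y\ra=\la Y\cdot\Phi''Y\ra-\tfrac{\hbar^2}4\la\Delta^2\Phi\ra-\sum_a\la\ts_a\partial_a\Phi\ra ,
\]
and therefore $\int_0^Sm(s)^2ds\le C\eta S$.

\emph{Step 4: the weight near crossings.} In the notation of Step 3,
\[
D=\int dQ\Big[\sum_{i,k}\big|y^i_{kk}+s(\delta_{ik}-\tfrac13)y^i\big|^2+\sum_{i}\sum_{k\ne l}|y^i_{kl}|^2+2s\Re\sum_{k\ne l}\la y^k,y^l_{kl}\ra\Big].
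\]
For any $j\ne i$, the sum over $k$ in the first term is at least
\[
\tfrac12|y^i_{ii}-y^i_{jj}+sy^i|^2\ge\tfrac12s^2|y^i|^2-s|y^i|\,|y^i_{ii}-y^i_{jj}| .
\]
The definition of $\J(A)$, with $A=v_kv_l^T-v_lv_k^T$, gives
\[
|\lambda_k-\lambda_l|\,|y^i_{kl}|\le C\hbar\Big(|\Xi_s|+\sum_n|\J_n\Xi_s|\Big).
\]
We use this for the pairs with $|\lambda_k-\lambda_l|>\eta$, and the definition of $m(s)$ for the others. The result is
\[
\tfrac12s^2\|N\Xi_s\|^2\le D(s)+Cs\big(m(s)+\hbar/\eta\big).
\]
Inserting this in \eqref{e:Dint} and applying Gr\"onwall's lemma, we find $D(s)\le CS^C\hbar^{1/8}$ on $[s_0,S]$.

\emph{Step 5: conclusion.} By \eqref{e:D} we have $\la|Y|^2\ra=\frac23s^2+O(1+S^C\hbar^{1/16})$ on $[0,S]$. The energy $\mathcal E$ of \eqref{e:JT} is bounded, and
\[
\tfrac d{ds}\la|Q|^2\ra=2\Re\la Q\cdot Y\ra,\qquad\tfrac d{ds}\Re\la Q\cdot Y\ra=\tfrac32\la|Y|^2\ra-\mathcal E .
\]
The leading terms of $\Re\la Q\cdot Y\ra$ and $\la|Q|^2\ra$ are thus $s^3/3$ and $s^4/6$. They cancel in $\la|Q-\frac s2Y|^2\ra$, which proves \eqref{e:JT1}. Finally,
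\[
\tfrac d{ds}\la b(Y/s)\ra=-\tfrac1s\sum_a\big\la(Y_a/s+\ts_a)\,\partial_ab(Y/s)\big\ra .
\]
By \eqref{e:D} this is $O(s^{-2}\sqrt D)$. Together with \eqref{e:s0} we obtain \eqref{e:JT2}.
\end{proof}

\section{Proofs}

\subsection{Proof of Theorem \ref{t:abs}}\label{s:abs}

Write $\Psi=\Psi_\alpha$. We identify a vector $\Theta\in\F$ with the function on $\R^3$ whose value at $x$ is $\Theta$ translated by $x$. On such functions $-i\nabla_x$ acts as $p$ and $H$ acts as $H_0$. For a real function $\chi(x,q)$ with translates $\chi_y(x,q)=\chi(x-y,q(\cdot+y))$,
\begin{equation}\label{e:I}
\|\chi\Theta\|^2=\la\Theta,\mathcal I[\chi]\Theta\ra_\F,\qquad\mathcal I[\chi]=\int dy\,\chi_y(0,q)^2 .
\end{equation}
If $\chi$ is bounded, Lipschitz and compactly supported in $x$, the IMS formula reads
\begin{equation}\label{e:IMS}
\la\chi\Psi,(H-E_\alpha)\chi\Psi\ra=\big\||\nabla_x\chi|\Psi\big\|^2+\tfrac1{4}\alpha^{-4}\big\||\nabla_q\chi|\Psi\big\|^2 .
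\end{equation}

Let $r=\alpha^{1/4}$, and let a superscript $<$ denote the Fourier cutoff $|k|\le r$. For $r\le\rho\le3r$, the operator $J_\rho f=\one_{B_\rho}f^<$ has norm at most $1$ and squared Hilbert--Schmidt norm $O(\alpha^{3/2})$. We have
\begin{equation}\label{e:split}
\phi(G_x)=V_{J_\rho q}(x)+\phi\big((1-J_\rho^*)G_x\big).
\end{equation}
For $|x|\le r/2$, the function $(1-J_\rho^*)G_x$ equals $G_x^>$ plus a vector of norm $O(r^{-1/2})$. Probabilities below refer to the law of $q$ in the state $\Psi\in\F$, in which the electron is at the origin.

\begin{lemma}\label{l:conc}
Let $\delta>0$. With probability tending to one, there is $y$ with $|y|\le r^{1/2}$ and $\|(q-\varphi_y)^<\|_{L^2(B_{2r}(y))}\le\delta$. Moreover $\|p\Psi\|\to\|\nabla\pP\|_2$.
\end{lemma}

\begin{proof}
Let $j(x)$ be real, normalized and supported in $|x|\le r^{1/2}$, with $\|\nabla j\|_2\to0$. By \eqref{e:IMS} and \eqref{e:upper}, the unit vector $j\Psi$ has energy at most $\eP+o(1)$. With $J=J_{3r}$ we have
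\[
\N\ge\|Jq\|_2^2-\tfrac12\alpha^{-2}\|J\|^2_{\rm HS}.
\]
By Lemma~\ref{l:LY}, the last term in \eqref{e:split} has expectation $o(1)$.

Write $(j\Psi)(x,q)=\omega(q)\psi_q(x)$ with $\|\psi_q\|_2=1$. Averaging over $q$ with weight $|\omega|^2$, we get $\E\,\mathcal G(\psi_q,Jq)\le\eP+o(1)$. By \eqref{e:coerc} there are $y(q)$ and $\vartheta(q)$ with
\[
\E\big(\|\psi_q-e^{i\vartheta}\psi_y\|_{H^1}^2+\|Jq-\varphi_y\|_2^2\big)\to0 .
\]
This gives the convergence of the kinetic energy. It also shows that $|x-y|\le r^{1/2}$ with probability tending to one, in which case $B_{2r}(y)\subset B_{3r}$. In the state $j\Psi$, the field $q(\cdot+x)$ seen from the electron has the law given by $\Psi$, and the lemma follows.
\end{proof}

Next we localize the center of the polaron. Fix a small $\kappa>0$ and set
\[
\varepsilon=\kappa^4,\qquad\ell=(\kappa\alpha)^{-1}.
\]
We send $\alpha\to\infty$ first and $\kappa\to0$ afterwards. Constants that depend on $\kappa$ are denoted by $C_\kappa$.

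Let $\zeta$ be smooth and decreasing, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Let $b_0=\|\partial_1\fP\|_2$ and $U(z)=b_0^{-1}\zeta(4|z|/r)\nabla\fP(z)$. Define
\[
d(y)=\|(q-\varphi_y)^<\|_{L^2(B_r(y))},\qquad Z(y)=\la U(\cdot-y),(q-\varphi_y)^<\ra\in\R^3 ,
\]
and, for $k=0,\dots,5$,
\[
\chi^{(k)}=c_0\,\ell^{-3/2}\,\zeta\Big(\frac{|Z(0)|}{2^k\ell}\Big)\,\zeta\Big(\frac{d(0)}{2^k\varepsilon}\Big)\,\zeta\Big(\frac{|x|}{2^{k-8}r}\Big),\qquad c_0^{-2}=b_0^{-3}\int\zeta(|z|)^2dz .
\]
On the support of $\chi^{(k)}$ we have $\chi^{(k+1)}=c_0\ell^{-3/2}$.

\begin{lemma}\label{l:part}
For large $\alpha$ we have $\mathcal I[\chi^{(k)}]\le C$ and $\mathcal I[\chi^{(0)}]\le1+C\varepsilon$. With probability tending to one, $\mathcal I[\chi^{(0)}]\ge1-C\varepsilon$.
\end{lemma}

\begin{proof}
Only points $y$ with $|y|\le r/4$ and $d(y)\le64\varepsilon$ contribute to \eqref{e:I}. Two such points satisfy $\|(\varphi_y-\varphi_{y'})^<\|_{L^2(B_{r/2}(y))}\le128\varepsilon$, and hence $|y-y'|\le C\varepsilon$. Fix one of them, $y_0$. On a ball of radius $C\varepsilon$ around it,
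\[
Z(y)=\la U(\cdot-y),(q-\varphi_{y_0})^<\ra+\la U(\cdot-y),(\varphi_{y_0}-\varphi_y)^<\ra .
\]
So $\nabla Z=b_0\one+O(\varepsilon)$ there, and $Z$ is injective on this ball. The change of variables $y\mapsto Z(y)$ gives the upper bounds.

For the lower bound, take $y_0$ from Lemma~\ref{l:conc} with $\delta=\varepsilon^2$. Then $|Z(y_0)|\le C\varepsilon^2$. The image under $Z$ of a ball of radius $C'\varepsilon^2$ around $y_0$ contains $B_{2\ell}$, and the other two cutoffs equal $1$ on this ball.
\end{proof}

Define $\mathcal C:\F\to\mathcal H$ by $\mathcal C\Theta=W(\fP)^*\chi^{(0)}\Theta$. Then $\mathcal C^*\mathcal C=\mathcal I[\chi^{(0)}]$.

\begin{lemma}\label{l:gs}
We have $E_\alpha=\eP+O(\alpha^{-2})$. Every sequence $\alpha\to\infty$ has a subsequence for which the following holds. There are a wave function $\Upsilon_0$ of the zero modes and a vector $\Upsilon\in\F$ with finitely many phonons, both independent of $\alpha$, such that
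\[
\|\mathcal C\Psi-\pP\otimes\Upsilon\|_1+\|\Upsilon-\Upsilon_{\rm B}\otimes\Upsilon_0\|+\big|\|\Upsilon_0\|-1\big|\le C\kappa
\]
for all large $\alpha$ in the subsequence.
\end{lemma}

\begin{proof}
Let $\xi=\xi^{(k)}=W(\fP)^*\chi^{(k)}\Psi$ and $\xi_\perp=(1-P_0)\xi$. By Lemma~\ref{l:part}, $\|\xi\|\le C$. After the Weyl shift we have $d(0)=\|J_rq\|_2$, and $Z(0)-q_0$ is the field tested with functions of norm $o(1)$. Since $P_0\phi P_0=0$,
\[
\la\xi,(\widetilde H-\eP)\xi\ra=\la\xi_\perp,(h-e_0)\xi_\perp\ra+\la\N\ra+2\Re\la\xi_\perp,\phi P_0\xi\ra+\la\xi_\perp,\phi\,\xi_\perp\ra .
\]

We decompose the last term as in \eqref{e:split}, and treat $\sigma_{\pP}$ in the same way. On the support of $\xi_\perp$ we have $\|J_rq\|_2\le64\varepsilon$, so the first part is at most $C\varepsilon\|\xi_\perp\|_1^2$. The second part is controlled by \eqref{e:LY}. For $|x|>r/2$ we use that $\xi_\perp=-P_0\xi$ there, which is exponentially small in $r$. For large $\alpha$ this gives
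\[
|\la\xi_\perp,\phi\,\xi_\perp\ra|\le C\varepsilon\big(\|\xi_\perp\|_1^2+\la\N_+\ra\big).
\]
Completing the square in $\xi_\perp$ produces a term $-(1+C\varepsilon)\mathcal A$. Using \eqref{e:bog} and $|Z(0)|\le64\ell$, we obtain
\begin{equation}\label{e:lower}
\la\xi,(\widetilde H-\eP-E_{\rm B})\xi\ra\ge c\varepsilon\|\xi_\perp\|_1^2+\tfrac12\la\mathbb B\ra-C\varepsilon\ell^2 ,
\end{equation}
where $\varepsilon\ell^2=\kappa^2\alpha^{-2}$.

The gradient $\nabla_x\chi^{(k)}$ is supported in $|x|\ge r/256$, where $P_0\xi^{(k+1)}$ is exponentially small. Therefore \eqref{e:IMS} shows, for $k\le4$, that the left side of \eqref{e:lower} is at most
\[
(E_\alpha-\eP-E_{\rm B})\|\xi\|^2+Cr^{-2}\|\xi_\perp^{(k+1)}\|^2+C\kappa^2\alpha^{-2}.
\]
With \eqref{e:upper} it follows that $\|\xi_\perp^{(k)}\|_1^2\le C_\kappa(r^{-2}\|\xi^{(k+1)}_\perp\|^2+\alpha^{-2})$. Four iterations give $\|\xi^{(1)}_\perp\|^2\le C_\kappa\alpha^{-2}$. For $k=0$ we conclude that
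\[
\|\xi_\perp\|_1\to0,\qquad\la\mathbb B\ra\le C\kappa^2\alpha^{-2}.
\]
Lemma~\ref{l:part} gives $\|\xi^{(0)}\|^2=1+O(\varepsilon)$, so the same inequalities bound $E_\alpha$ from below.

By \eqref{e:bog}, $P_0\xi^{(0)}=\pP\otimes\Upsilon_{\rm B}\otimes\Upsilon_{0,\alpha}+O(\kappa)$, and the expected number of quanta in $\Upsilon_{0,\alpha}$ is at most $C_\kappa$. There are only three zero modes, so the $\Upsilon_{0,\alpha}$ lie in a compact set. We take a limit $\Upsilon_0$ and approximate $\Upsilon_{\rm B}\otimes\Upsilon_0$ by a vector with finitely many phonons.
\end{proof}

We can now prove the theorem, working along the subsequence of Lemma~\ref{l:gs}. The commutator of $p_j$ with the cutoff is $O(r^{-1})$, so
\begin{equation}\label{e:cur1}
\|\mathcal Cp_j\Psi-p_j\pP\otimes\Upsilon\|\le C\kappa .
\end{equation}
By Lemma~\ref{l:conc} this implies $\sum_j\la p_j\Psi,(1-\mathcal C^*\mathcal C)p_j\Psi\ra\le C\kappa$. Since $-C\varepsilon\le1-\mathcal C^*\mathcal C\le1$, we get
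\begin{equation}\label{e:cur2}
\|p_3\Psi-\mathcal C^*(p_3\pP\otimes\Upsilon)\|\le C\kappa^{1/2}.
\end{equation}

The vector $\mathcal C^*\Xi$ is the integral of all translates of $\chi^{(0)}W(\fP)\Xi$. The derivatives $\nabla_x$ and $\nabla_q$ commute with this integral and preserve supports. By Lemma~\ref{l:part}, $\mathcal C^*$ is therefore bounded between the form domains, uniformly in $\alpha$.

Let $\chi$ be the product of the three cutoffs in $\chi^{(0)}$, after the Weyl shift. Then
\[
[\N,\chi]=(\N\chi)-\alpha^{-2}a(\nabla_q\chi),\qquad|\N\chi|\le C_\kappa\alpha^{-2},\qquad|\nabla_q\chi|\le C\alpha .
\]
The bound on $\N\chi$ uses $\|J_r\|^2_{\rm HS}\le\alpha^2$. Treating $[-\Delta,\chi]$ in the same way, we find
\begin{equation}\label{e:inter}
\|(H_0\mathcal C^*-\mathcal C^*\widetilde H)\Xi\|\le C_\kappa\big(\alpha^{-1}\|\N_+^{1/2}\Xi\|+r^{-1}\|\Xi\|_{H^1(|x|\ge r/256)}\big).
\end{equation}

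First let $t$ be fixed and $\Xi_t=e^{-it(h-e_0)}p_3\pP\otimes\Upsilon$. By \eqref{e:LY2}, $(\widetilde H-E_\alpha-i\partial_t)\Xi_t$ is $O(\alpha^{-1})$ in $\|\cdot\|_{-1}$. Hence \eqref{e:inter} and \eqref{e:duh} give
\begin{equation}\label{e:fixed}
e^{-it(H_0-E_\alpha)}\mathcal C^*\Xi_0=\mathcal C^*\Xi_t+o(1).
\end{equation}
By \eqref{e:cur1} and \eqref{e:cur2}, the Fourier transforms of $\mu_\alpha$ and $\mu_{\rm FC}$ at $t$ differ by $O(\kappa^{1/2})+o(1)$. Since $\kappa$ and the initial sequence were arbitrary, (a) follows.

For (b), choose $F_0\in C_c(\R)$ equal to $1$ near $e-e_0$ and vanishing on the rest of the spectrum of $h-e_0$. Integrating \eqref{e:fixed} in $t$, we obtain
\[
F_0(H_0-E_\alpha)\,\mathcal C^*(p_3\pP\otimes\Upsilon)=\mathcal C^*(u_e\otimes\Upsilon)+o(1).
\]
For large $\alpha$, the function in \eqref{e:line} is unchanged when multiplied by $F_0$.

The operator $\alpha\mathcal M_e$ does not depend on $\alpha$. Let $\Xi_t=e^{-it\mathcal M_e}u_e\otimes\Upsilon$ with $|t|\le C\alpha$. All moments of $\alpha^2\N$ in this state are bounded. Therefore the right side of \eqref{e:res}, with $D=\N$, is $O(\alpha^{-2})$ in $\|\cdot\|_{-1}$.

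For the vector $(1-R_e\phi)\Xi_t$, the right side of \eqref{e:inter} is $O(\alpha^{-2}+r^{-1}\alpha^{-1})$, because $\Xi_t$ decays exponentially in $x$ and $\|R_e\phi\,\Xi_t\|_1=O(\alpha^{-1})$. Both errors are $o(\alpha^{-1})$, and so is $E_\alpha-\eP$. Thus for every fixed $s$,
\[
e^{-is\alpha(H_0-E_\alpha-e+e_0)}\,\mathcal C^*(u_e\otimes\Upsilon)=\mathcal C^*\big(e^{-is\alpha\mathcal M_e}u_e\otimes\Upsilon\big)+o(1).
\]
By Fourier inversion and approximation, the exponentials may be replaced by $F$. With \eqref{e:cur1} and \eqref{e:cur2}, the left side of \eqref{e:line} is then
\[
\big\la u_e\otimes\Upsilon,F(\alpha\mathcal M_e)\,u_e\otimes\Upsilon\big\ra+O(\kappa^{1/2})+o(1).
\]
The matrix $\alpha\mathcal M_e=(\alpha\phi(g_{ij}))$ does not involve the zero modes, and in the state $\Upsilon_{\rm B}$ it has the law of $M_e$. This proves (b).

For (c), note that $|\la\psi_3,p_3\pP\ra|=\frac12(e_1-e_0)\la\psi_3,x_3\pP\ra>0$. By \eqref{e:g} and the rotation invariance of $K$,
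\[
M_{e_1}=w_0X_0+w_2X ,
\]
where $X$ is a standard Gaussian vector in $\mathbb S$, independent of $X_0$. The law of $X$ is rotation invariant, so $\E F(M_{e_1})=\frac13\E\tr F(M_{e_1})$. It remains to find the mean eigenvalue density of $X$. Write the eigenvalues as $\lambda$ and $-\frac\lambda2\pm\sqrt z$. The Vandermonde determinant shows that the density of $\lambda$ is proportional to
\[
e^{-3\lambda^2/4}\int_0^\infty\big|\tfrac94\lambda^2-z\big|\,e^{-z}\,dz=\big(\tfrac94\lambda^2-1\big)e^{-3\lambda^2/4}+2e^{-3\lambda^2}.
\]
This function has integral $\sqrt{3\pi}$, which gives \eqref{e:dens}. \hfill$\square$

\subsection{Proof of Theorem \ref{t:dyn}}\label{s:dyn}

We set
\[
\theta=(\log\alpha)^{-2},\qquad S=(\log\alpha)^3,\qquad\tau_0=(\alpha\beta)^{-1/2},\qquad\tau_1=\tau_0S .
\]
A quantity is called \emph{negligible} if it is $O(\alpha^{-c})$ for some $c>0$. Factors that are powers of $\log\alpha$ do not affect this property.

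Fix an axis $v$. Up to a phase, the vector $\xi_\tau=W(\varphi^v_\tau)^*\Psi_{\alpha^2\tau}$ solves
\begin{equation}\label{e:fluct}
i\alpha^{-2}\partial_\tau\xi_\tau=\mathcal L_\tau\xi_\tau,\qquad\mathcal L_\tau=h_\tau-e_\tau+\N+\phi(\delta G),\qquad\delta G=G_x-\sigma_{\psi^v_\tau}.
\end{equation}
This follows from \eqref{e:LP} as in \cite[Section 3.1]{LMRSS}. Let $P_\tau=|\psi^v_\tau\ra\la\psi^v_\tau|$. We measure the fluctuations by
\begin{equation}
L=L_\tau=\tau^{-2}\N_++2\tau^{-4}|\bq|^2 .
\end{equation}
The following stability result is proved at the end of the section.

\begin{lemma}\label{l:stab}
For small $T$ there are orthogonal projections $\PP_\tau$, $\tau_1\le\tau\le T$, with $\|\PP_\tau-P_\tau\|\le C\theta$ and with the following property. Let $\|y\|\le1$ and $y=\one(L_{\tau_1}\le\theta^2)y$, and let $\xi_\tau$ solve \eqref{e:fluct} with $\xi_{\tau_1}=\PP_{\tau_1}y$. Then $(1-\PP_\tau)\xi_\tau$ and $\one(L_\tau>3\theta^2)\xi_\tau$ are negligible, uniformly in $\tau$, $v$ and $y$.
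\end{lemma}

\emph{Reduction to five modes.} Write $\F=L^2(\mathbb S)\otimes\F'$, where $Q=\alpha\bq$ is the coordinate on $\mathbb S$. We identify $\Ran P_1$ with $\mathbb C^3$. Both terms in \eqref{e:dyn} are continuous in the initial state, uniformly in $\alpha$, $t$ and $O$. We may therefore replace $\psi_u\otimes\Upsilon$ by a regular vector $\Xi_0$ whose $\F'$-components lie in a finite-dimensional space of vectors with finitely many phonons. The definition of $\nu$ before Lemma~\ref{l:JT} extends \eqref{e:nu} to such vectors.

By \eqref{e:g} we have $\mathcal M_{e_1}=\phi(g_0)+2\beta\bq$. Let $\Xi_t$ evolve with
\[
\N+\mathcal M_{e_1}-|\bq|^2=\big(|\bp|^2+2\beta\bq\big)+\big(\N'+\phi(g_0)\big)+\text{const},
\]
where $\N'$ is the number operator on $\F'$. The second bracket acts on $\F'$. It rotates the modes and displaces the field by $(e^{-i\tau}-1)g_0$. The first bracket generates \eqref{e:JT}, with
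\[
\hbar=\tau_0/2,\qquad\tau=\tau_0s,\qquad\bq=\beta\tau_0^2Q,\qquad\bp=\beta\tau_0Y .
\]

We estimate \eqref{e:res} with $D=|\bq|^2$, for $\tau\le\tau_1$. Split $G_x-\sigma_{\pP}$ into its component in the span of $g_0,f_1,\dots,f_5$ and the rest. The first part couples only to the position variables of these six modes, all moments of which are of size $O(S^2/\alpha)$ by \eqref{e:mom}. The remaining modes contain a bounded number of quanta, so \eqref{e:LY2} applies to the second part.

Hence each factor $\phi$, $\mathcal M_{e_1}$ or $|\bq|$ costs $O(S^2/\alpha)$, while $[\N,\phi]$ costs $O(\alpha^{-2})$. The residual is $O(S^4\alpha^{-2})$ in $\|\cdot\|_{-1}$, and the length of the time interval is $t_1=\alpha^2\tau_1=O(S\alpha^{3/2})$. By \eqref{e:duh}, up to a phase,
\begin{equation}\label{e:onset}
\Psi_{t_1}=\widehat\Xi+\text{negligible},\qquad\widehat\Xi:=W(\fP)\Xi_{t_1}.
\end{equation}

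\emph{Decomposition into packets.} Let $\mathcal T$ be the coherent state transform of width $\sqrt\hbar$ in the five modes, and $\operatorname{Op}(a)=\mathcal T^*a\mathcal T$. In the variables $(Q/S^2,Y/S)$, consider the compact surface formed by the points $z_v=-(\frac12n_v,n_v)$. By \eqref{e:D} and \eqref{e:JT1}, the mean square distance from this surface under $|\mathcal T\widehat\Xi|^2$ is $O(S^{-2})$.

For a small constant $c$, choose a maximal $c\theta$-separated set of axes $v_k$. There are $O(\theta^{-2})$ of them. Choose smooth symbols $a_k\ge0$, supported within distance $Cc\theta$ of $z_{v_k}$, such that $\sum a_k\le1$, with equality within distance $c\theta$ of the surface. Let $y_k=\operatorname{Op}(a_k)\widehat\Xi$. Then
\begin{equation}\label{e:yk}
\Big\|\widehat\Xi-\sum_ky_k\Big\|\le\frac C{S\theta}=o(1),\qquad\sum_k\|y_k\|^2\le1,\qquad\sum_k\|(1-v_kv_k^T)y_k\|^2\le C\theta^2 .
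\end{equation}
The last bound follows again from \eqref{e:D} and \eqref{e:JT1}.

Denote by $L^k_\tau$ and $\PP^k_\tau$ the operators of Lemma~\ref{l:stab} for the axis $v_k$, conjugated back with $W(\varphi^{v_k}_\tau)$. By \eqref{e:exp}, $L^k_{\tau_1}$ is a sum of two commuting operators. One acts on $\F'$ and is negligible on $y_k$. The other is an oscillator in the five modes. Up to negligible terms on the support of $a_k$, its symbol is
\[
\beta^2\big(|Y/S+n_{v_k}|^2+2|Q/S^2+\tfrac12n_{v_k}|^2\big),
\]
which is at most $\theta^2/4$ there if $c$ is small. All symbols vary on scales that are powers of $\log\alpha$, whereas $\hbar\sim\alpha^{-1/2}$. By the semiclassical calculus, $\one(L^k_{\tau_1}>\theta^2)y_k$ is negligible. We define
\[
\Phi_k(\tau)=e^{-i\alpha^2(\tau-\tau_1)H}\,\PP^k_{\tau_1}\one(L^k_{\tau_1}\le\theta^2)\,y_k .
\]
Lemma~\ref{l:stab} applies to each $\Phi_k$. Moreover $\sum_k\|\Phi_k(\tau_1)-y_k\|^2\le C\theta^2$ by \eqref{e:yk}.

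These vectors are almost orthogonal. Multiplication by a component of $\bq$ raises $L$ by at most $C\alpha^{-2}\tau^{-3}$ (see Step 1 below). Hence
\[
\big\||\bq|^m\one(L\le3\theta^2)\big\|\le(C\theta\tau^2)^m\qquad\text{for }m\le\log\alpha .
\]
By Chebyshev's inequality, $\Phi_k(\tau)$ is supported, up to a negligible vector, where $\bq$ lies within $C\theta\tau^2$ of its value for $\varphi^{v_k}_\tau$. The same holds for $y_k$ at time $\tau_1$.

By \eqref{e:exp}, each of these regions meets a bounded number of the others. In that case we call $k$ and $l$ neighbors, and their axes are at distance $O(\theta)$. It follows that
\begin{equation}\label{e:orth}
\Big\|\sum_kb_k\big(\Phi_k(\tau_1)-y_k\big)\Big\|=o(1)\qquad\text{whenever }|b_k|\le1 .
\end{equation}
With \eqref{e:onset} and \eqref{e:yk} we obtain, up to a phase, $\Psi_{\alpha^2\tau}=\sum_k\Phi_k(\tau)+o(1)$ for $\tau_1\le\tau\le T$.

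\emph{Computation of the expectation.} Let $B=O\otimes e^{i\phi(f)}$ and
\[
b(v)=\la\psi^v_\tau,O\psi^v_\tau\ra\,e^{2i\Re\la f,\varphi^v_\tau\ra}.
\]
The operator $B$ shifts $\bq$ by $O(\alpha^{-2})$. So $\la\Phi_l,B\Phi_k\ra$ and $\la\Phi_l,\Phi_k\ra$ are negligible unless $k$ and $l$ are neighbors. For neighbors, Lemma~\ref{l:stab} and the continuity of $\psi^v_\tau$ in $v$ give
\[
\big|\la\Phi_l,B\Phi_k\ra-b(v_k)\la\Phi_l,\Phi_k\ra\big|\le o(1)\|\Phi_l\|\|\Phi_k\|+\text{negligible}.
\]
The scalar products $\la\Phi_l,\Phi_k\ra$ do not depend on time. Summing over $k,l$ and using \eqref{e:orth}, we find
\[
\la\Psi_{\alpha^2\tau},B\Psi_{\alpha^2\tau}\ra=\Big\la\widehat\Xi,\operatorname{Op}\Big(\sum_kb(v_k)a_k\Big)\widehat\Xi\Big\ra+o(1).
\]
By \eqref{e:JT2}, the law of $Y/S$ converges weakly to that of $-n_v$ under $\nu$. The functions $b$ are bounded and equicontinuous as $\tau$ and $O$ vary. Hence the right side is $\int b\,d\nu+o(1)$, uniformly. This proves \eqref{e:dyn}, and the bound in trace norm is the case $f=0$. \hfill$\square$

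\begin{proof}[Proof of Lemma \ref{l:stab}]
Let $\hbar_\tau=\alpha^{-2}\tau^{-3}$, which is at most $C\alpha^{-1/2}$ for $\tau\ge\tau_1$.

\emph{Step 1: functions of $L$.} The operator $L$ is a sum of harmonic oscillators with two frequencies, both $O(\hbar_\tau)$. So each linear or quadratic expression $X$ in the field operators is a sum of a bounded number of terms $X_\delta$ with
\[
LX_\delta=X_\delta(L+\delta),\qquad|\delta|\le C\hbar_\tau .
\]
These terms are averages of $e^{-is\delta}e^{isL}Xe^{-isL}$. They therefore obey the same bounds relative to $L$ as $X$ does. For a smooth function $F$,
\begin{equation}\label{e:calc}
[F(L),X_\delta]=\big(F(L)-F(L-\delta)\big)X_\delta,\qquad F(L)'=\sum_\delta\frac{F(L)-F(L-\delta)}\delta\,(L')_\delta .
\end{equation}
Here the prime is either $\partial_\tau$ or a Heisenberg derivative, and the quotient means the derivative of $F$ if $\delta=0$.

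On the spectral subspace $L\le7\theta^2$, the operator $\N_+^{1/2}$ is $O(\theta\tau)$ and $\bq$ is $O(\theta\tau^2)$. By \eqref{e:LY2}, $\phi(\delta G)$ and $\pi(\delta G)$ are then $O(\theta\tau)$ as maps from $H^1$ to $H^{-1}$. Optimizing over $\Lambda$ in Lemma~\ref{l:LY} gives, on the same subspace,
\begin{equation}\label{e:interp}
|\la\Phi,\pi(\delta G)\Phi'\ra|\le C\theta\tau\,\|\Phi\|_1\|\Phi'\|_1^{1/2}\|\Phi'\|^{1/2}.
\end{equation}

Let $\bar P_\tau$ project onto the three eigenfunctions of Lemma~\ref{l:axial}. That lemma and \eqref{e:g} give, as $3\times3$ matrices,
\begin{equation}\label{e:block}
\bar P_\tau\,\phi(\delta G)\,\bar P_\tau=2\beta(\bq-v^T\bq v)+\phi\big(O(\tau^2)\big).
\end{equation}
In the last term, the field is tested with functions of norm $O(\tau^2)$. The same formula holds for $\pi(\delta G)$, with $\beta\bp$ in place of $2\beta\bq$.

\emph{Step 2: the projection.} Let $\chi=\chi(L/\theta^2)$ be a smooth cutoff, equal to $1$ on $[0,5]$ and supported in $[0,6]$. Define
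\[
\mathcal V=\chi\big(\N+\phi(\delta G)\big)\chi,\qquad\widetilde{\mathcal L}=h_\tau-e_\tau+\mathcal V,\qquad\Sigma=|h_\tau-e_\tau|+\tau^2 .
\]
The operator $\Sigma$ is comparable to $\tau^2$ on $\Ran\bar P_\tau$ and to $1-\Delta$ on its complement. Recall also that $\partial_\tau h_\tau=O(\tau)$. Step 1 then gives
\begin{equation}\label{e:rel}
\|\Sigma^{-1/2}\mathcal V\Sigma^{-1/2}\|\le C\theta,\qquad\|\Sigma^{-1/2}(\partial_\tau^m\widetilde{\mathcal L})\Sigma^{-1/2}\|\le C\tau^{-m}\quad(m=1,2).
\end{equation}
For the first bound, the block \eqref{e:block} is $O(\theta\tau^2)$ and is divided by $\tau^2$. The other blocks of $\phi(\delta G)$ are $O(\theta\tau)$ and are divided by at least $c\tau$. The term $\N$ is $O(\theta^2\tau^2)$.

It follows that the resolvent of $\widetilde{\mathcal L}$ has a convergent Neumann series on the circle $|z|=\gamma_\tau/2$. Let $\PP=\PP_\tau$ be the corresponding Riesz projection, and let $R$ be the reduced resolvent of $h_\tau$ at $e_\tau$. The circle has length $O(\tau^2)$, and $\Sigma^{-1/2}$ maps $L^2$ to $H^1$ with norm $O(\tau^{-1})$. Hence, as maps from $L^2$ to $H^1$,
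\begin{equation}\label{e:P}
\PP=P_\tau-R\mathcal VP_\tau-P_\tau\mathcal VR+O(\theta^2),
\end{equation}
and the first order terms are $O(\theta)$. By \eqref{e:calc}, the commutator of $\PP$ with a smooth function of $L/\theta^2$ is negligible in the same norm.

\emph{Step 3: adiabatic invariance.} Let $\tilde\xi_\tau$ solve \eqref{e:fluct} with $\widetilde{\mathcal L}$ in place of $\mathcal L_\tau$, with the same initial value. As a form on $H^1$, $\partial_\tau\widetilde{\mathcal L}$ is bounded. Differentiating the energy, we find that $\|\tilde\xi_\tau\|_1\le C$.

We use the standard proof of the adiabatic theorem (see, e.g., \cite{T}). Let $X$ be the off-diagonal solution of $[\widetilde{\mathcal L},X]=\partial_\tau\PP$. It is given by a contour integral of $\partial_\tau\PP$ between two resolvents. By \eqref{e:rel}, $\|X\|\le C\tau^{-3}$ and $\|\partial_\tau X\|\le C\tau^{-4}$. The expectation of $\PP+i\alpha^{-2}X$ has derivative $i\alpha^{-2}\la\partial_\tau X\ra$. Therefore
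\begin{equation}\label{e:adiab}
\|(1-\PP_\tau)\tilde\xi_\tau\|^2\le C\hbar_{\tau_1}.
\end{equation}

\emph{Step 4: the Lyapunov inequality.} The Heisenberg derivative of $L$ under $\mathcal L_\tau$ is
\[
\dot L=-2\tau^{-3}\N_+-8\tau^{-5}|\bq|^2+2\tau^{-4}(\bq\cdot\bp+\bp\cdot\bq)-2\tau^{-2}\pi(\delta G).
\]
We claim that for $y'$ in the spectral subspace $L\le4\theta^2$,
\begin{equation}\label{e:lyap}
\la\PP y',\chi\dot L\chi\,\PP y'\ra\le C_0\big(\theta^2+\theta^3/\tau\big)\|y'\|^2 .
\end{equation}

We insert \eqref{e:P}. The first three terms of $\dot L$ are $O(\theta^2/\tau)$, so for them $\PP$ may be replaced by $P_\tau$. The last term is $O(\theta/\tau)$ as a form on $H^1$, and $P_\tau\pi(\delta G)P_\tau=0$. Up to $O(\theta^3/\tau)$ it contributes
\[
2\tau^{-2}P_\tau\big(\pi(\delta G)R\,\phi(\delta G)+\phi(\delta G)R\,\pi(\delta G)\big)P_\tau .
\]
The cutoffs $\chi$ have dropped out here, by Step 1. The part of $R$ outside $\Ran\bar P_\tau$ gives $O(\theta^2)$. On $\Ran(\bar P_\tau-P_\tau)$ we have $R=\gamma_\tau^{-1}$. Let $\Pi$ be the orthogonal projection of $\mathbb S$ onto the matrices $vw^T+wv^T$ with $w\perp v$. By \eqref{e:block} and Lemma~\ref{l:axial}, this second part of $R$ gives
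\[
2\tau^{-4}(\bp\cdot\Pi\bq+\Pi\bq\cdot\bp)+O(\theta^2).
\]
Since $\N_+\ge|\bp|^2$, the sum of the main terms is at most
\[
-2\tau^{-3}\big|\bp-\tau^{-1}(1+\Pi)\bq\big|^2-6\tau^{-5}|(1-\Pi)\bq|^2\le0 .
\]
This proves \eqref{e:lyap}. The exact cancellation in the range of $\Pi$ reflects the fact that rotating the axis is a neutral direction.

\emph{Step 5: propagation.} Let
\[
\Theta(\tau)=\theta^2+C_0\theta^2\big(\tau+\theta\log(\tau/\tau_1)\big).
\]
If $T$ is small and $\alpha$ is large, then $\Theta\le2\theta^2$, because $\theta\log\alpha\to0$. Choose a smooth $F$ with $F=1$ on $(-\infty,0]$, $F=0$ on $[1,\infty)$ and $F'=-g^2$, where $g$ is smooth. We evaluate $F$ and $g$ at $(L-\Theta)/\theta^2$. By Step 1, $\widetilde{\mathcal L}$ and $\mathcal L_\tau$ have the same commutator with $F$. Hence \eqref{e:calc} gives
\[
\tfrac d{d\tau}\la\tilde\xi,F\tilde\xi\ra=\theta^{-2}\big(\dot\Theta\,\|g\tilde\xi\|^2-\la g\tilde\xi,\chi\dot L\chi\,g\tilde\xi\ra\big)+\tau^{-1}\cdot\text{negligible}.
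\]
By Steps 2 and 3, the vector $(1-\PP)g\tilde\xi$ is negligible in norm and bounded in $\|\cdot\|_1$. By \eqref{e:interp}, we may therefore replace $g\tilde\xi$ by $\PP g\tilde\xi$ in the second term. Then \eqref{e:lyap} shows that the bracket is nonnegative.

At time $\tau_1$, the vector $(1-F)\tilde\xi=[\PP,F]y$ is negligible. Since $\int_{\tau_1}^Td\tau/\tau\le C\log\alpha$, the expectation of $1-F$ remains negligible. In particular, $\one(L>3\theta^2)\tilde\xi_\tau$ is negligible.

\emph{Step 6: removal of the cutoff.} Let $F_1$ be a smooth function of $L/\theta^2$, equal to $1$ on $[0,\frac72]$ and supported in $[0,4]$. By Step 1, $F_1\widetilde{\mathcal L}=F_1\mathcal L_\tau$. Therefore
\[
\tfrac d{d\tau}\la\xi_\tau,F_1\tilde\xi_\tau\ra=\la\xi_\tau,\dot F_1\tilde\xi_\tau\ra ,
\]
where $\dot F_1$ is the Heisenberg derivative under $\mathcal L_\tau$. By \eqref{e:calc}, $\dot F_1=\dot F_1\one(L>3\theta^2)$.

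The initial vector $\PP_{\tau_1}y$ is bounded in $\|\cdot\|_1$ and lies in the subspace $L\le6\theta^2$. It thus has bounded energy, and $\|\xi_\tau\|_1\le C$. By Step 5 and \eqref{e:interp}, the derivative above is $\tau^{-1}$ times a negligible quantity. Both evolutions preserve the norm, so $\xi_\tau-\tilde\xi_\tau$ is negligible. The lemma now follows from \eqref{e:adiab} and Step 5.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BGM} B.~Baumgartner, H.~Grosse, A.~Martin, The Laplacian of the potential and the order of energy levels, Phys. Lett. B 146 (1984), 363.
\bibitem{Br} M.~Brooks, Proof of the Landau--Pekar formula for the effective mass of the polaron at strong coupling, arXiv:2409.08835.
\bibitem{BM} M.~Brooks, D.~Mitrouskas, Asymptotic series for low-energy excitations of the Fr\"ohlich polaron at strong coupling, arXiv:2306.16373.
\bibitem{BS1} M.~Brooks, R.~Seiringer, The Fr\"ohlich polaron at strong coupling: Part I, Commun. Math. Phys. 404 (2023), 287.
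\bibitem{BS2} M.~Brooks, R.~Seiringer, The Fr\"ohlich polaron at strong coupling: Part II, arXiv:2211.03353.
\bibitem{DCM} G.~De Filippis, V.~Cataudella, A.~S.~Mishchenko, C.~A.~Perroni, J.~T.~Devreese, Phys. Rev. Lett. 96 (2006), 136405.
\bibitem{DDG} J.~Devreese, J.~De Sitter, M.~Goovaerts, Phys. Rev. B 5 (1972), 2367.
\bibitem{DV} M.~D.~Donsker, S.~R.~S.~Varadhan, Asymptotics for the polaron, Comm. Pure Appl. Math. 36 (1983), 505.
\bibitem{FRS} D.~Feliciangeli, S.~Rademacher, R.~Seiringer, Persistence of the spectral gap for the Landau--Pekar equations, Lett. Math. Phys. 111 (2021), 19.
\bibitem{FKG} C.~Fermanian Kammerer, P.~G\'erard, Mesures semi-classiques et croisement de modes, Bull. Soc. Math. France 130 (2002), 123.
\bibitem{FG} R.~L.~Frank, Z.~Gang, Derivation of an effective evolution equation for a strongly coupled polaron, Anal. PDE 10 (2017), 379.
\bibitem{FS} R.~L.~Frank, B.~Schlein, Dynamics of a strongly coupled polaron, Lett. Math. Phys. 104 (2014), 911.
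\bibitem{FSe} R.~L.~Frank, R.~Seiringer, Quantum corrections to the Pekar asymptotics of a strongly coupled polaron, Comm. Pure Appl. Math. 74 (2021), 544.
\bibitem{Gr} M.~Griesemer, On the dynamics of polarons in the strong-coupling limit, Rev. Math. Phys. 29 (2017), 1750030.
\bibitem{Gro} E.~P.~Gross, Strong coupling polaron theory and translational invariance, Ann. Phys. 99 (1976), 1.
\bibitem{Ha} G.~A.~Hagedorn, Molecular propagation through electron energy level crossings, Mem. Amer. Math. Soc. 111 (1994), no.~536.
\bibitem{KED} E.~Kartheuser, R.~Evrard, J.~Devreese, Phys. Rev. Lett. 22 (1969), 94.
\bibitem{KD} S.~N.~Klimin, J.~T.~Devreese, Phys. Rev. B 89 (2014), 035201.
\bibitem{LMM} J.~Lampart, D.~Mitrouskas, K.~My\'sliwy, On the global minimum of the energy-momentum relation for the polaron, Math. Phys. Anal. Geom. 26 (2023), 17.
\bibitem{LaPe} L.~D.~Landau, S.~I.~Pekar, Effective mass of a polaron, Zh. Eksp. Teor. Fiz. 18 (1948), 419.
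\bibitem{Lax} M.~Lax, The Franck--Condon principle and its application to crystals, J. Chem. Phys. 20 (1952), 1752.
\bibitem{Le} E.~Lenzmann, Uniqueness of ground states for pseudorelativistic Hartree equations, Anal. PDE 2 (2009), 1.
\bibitem{LMRSS} N.~Leopold, D.~Mitrouskas, S.~Rademacher, B.~Schlein, R.~Seiringer, Landau--Pekar equations and quantum fluctuations for the dynamics of a strongly coupled polaron, Pure Appl. Anal. 3 (2021), 653.
\bibitem{LRSS} N.~Leopold, S.~Rademacher, B.~Schlein, R.~Seiringer, The Landau--Pekar equations: adiabatic theorem and accuracy, Anal. PDE 14 (2021), 2079.
\bibitem{Li} E.~H.~Lieb, Existence and uniqueness of the minimizing solution of Choquard's nonlinear equation, Stud. Appl. Math. 57 (1977), 93.
\bibitem{LS} E.~H.~Lieb, R.~Seiringer, Divergence of the effective mass of a polaron in the strong coupling limit, J. Stat. Phys. 180 (2020), 23.
\bibitem{LT} E.~H.~Lieb, L.~E.~Thomas, Exact ground state energy of the strong-coupling polaron, Commun. Math. Phys. 183 (1997), 511.
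\bibitem{LY} E.~H.~Lieb, K.~Yamazaki, Ground-state energy and effective mass of the polaron, Phys. Rev. 111 (1958), 728.
\bibitem{MNP} A.~S.~Mishchenko, N.~Nagaosa, N.~V.~Prokof'ev, A.~Sakamoto, B.~V.~Svistunov, Phys. Rev. Lett. 91 (2003), 236401.
\bibitem{M} D.~Mitrouskas, A note on the Fr\"ohlich dynamics in the strong coupling limit, Lett. Math. Phys. 111 (2021), 45.
\bibitem{MMS} D.~Mitrouskas, K.~My\'sliwy, R.~Seiringer, Optimal parabolic upper bound for the energy-momentum relation of a strongly coupled polaron, arXiv:2203.02454.
\bibitem{Mi} T.~Miyao, Nondegeneracy of ground states in nonrelativistic quantum field theory, J. Operator Theory 64 (2010), 207.
\bibitem{OB} M.~C.~M.~O'Brien, J. Phys. C 4 (1971), 2524.
\bibitem{Pe} S.~I.~Pekar, Untersuchungen \"uber die Elektronentheorie der Kristalle, Akademie-Verlag, Berlin, 1954.
\bibitem{T} S.~Teufel, Adiabatic perturbation theory in quantum dynamics, Lecture Notes in Math. 1821, Springer, 2003.
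\bibitem{TI} Y.~Toyozawa, M.~Inoue, J. Phys. Soc. Japan 21 (1966), 1663.
\end{thebibliography}

\end{document}
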